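\documentclass{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{conj}[lem]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}
\newtheorem{ex}[lem]{Example}

\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\rr}{\mathfrak{r}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\aaa}{\mathfrak{a}}
\newcommand{\bb}{\mathfrak{b}}
\newcommand{\cc}{\mathfrak{c}}
\newcommand{\ttt}{\mathfrak{t}}
\newcommand{\uu}{\mathfrak{u}}
\newcommand{\PP}{\mathfrak{P}}
\newcommand{\x}{\mathbf{x}}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\ann}{Ann}
\DeclareMathOperator{\supp}{Supp}
\DeclareMathOperator{\spec}{Spec}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Ht}{ht}
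\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tor}{Tor}

\begin{document}

\begin{center}
\large\textbf{Multiplicities and a Dimension Inequality\\ in Arbitrary Characteristic}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip
\small
We prove a strengthened form of a conjecture of Sather-Wagstaff. Let $M$ be a finite module over any local ring $(R,\m)$. Let $\p,\q$ be primes in its support with $\sqrt{\p+\q}=\m$ and $\dim(M_\p)+\dim(R/\p)=\dim(M_\q)+\dim(R/\q)=\dim(M)$. If $e(M)<e(M_\p)+e(M_\q)$, then
\[ \dim(R/\p)+\dim(R/\q)\leq\dim(M). \]
We extend this to any number of primes and refine it using the tangent cone of $M$. It follows that $\p^{(m)}\cap\q^{(n)}\subseteq\m^{m+n}$ for primes of complementary dimension with $\sqrt{\p+\q}=\m$ in every regular local ring, which includes the conjecture of Kurano and Roberts. For analytically ramified primes we use the recent solution of Lech's conjecture. The conjectures of Sather-Wagstaff and of Kurano and Roberts are proved without it.
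\normalsize

\section{Introduction}

All rings are commutative. Except for the auxiliary objects in Theorem~\ref{thm:tilt} and Section~\ref{sec:main}, rings are Noetherian and modules are finitely generated.

Let $(R,\m)$ be a regular local ring with primes $\p,\q$ such that $\sqrt{\p+\q}=\m$. Serre~\cite{serre} proved that $\dim(R/\p)+\dim(R/\q)\leq\dim(R)$. He conjectured that, when equality holds, the intersection multiplicity
\[ \chi(R/\p,R/\q)=\sum_i(-1)^i\len(\Tor_i^R(R/\p,R/\q)) \]
is positive. Kurano and Roberts~\cite[Theorem 3.2]{kr} showed that positivity forces the containment (SP-1) below if $R$ contains a field or is ramified, and they conjectured it for all regular local rings. The symmetric form (SP-2) is due to Sather-Wagstaff~\cite{sw:int}. We take the labels from~\cite{sw:sym}.

\begin{conj}\label{conj:sp}
Let $(R,\m)$ be a regular local ring with primes $\p,\q$ such that $\sqrt{\p+\q}=\m$ and $\dim(R/\p)+\dim(R/\q)=\dim(R)$. Then for all $m,n\geq1$:
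\begin{description}
\item[\rm(SP-1)] $\p^{(m)}\cap\q\subseteq\m^{m+1}$;
\item[\rm(SP-2)] $\p^{(m)}\cap\q^{(n)}\subseteq\m^{m+n}$.
\end{description}
\end{conj}

The order of $f$ along $\p$ is the multiplicity of $R_\p/(f)$, so these are assertions about hypersurfaces. Sather-Wagstaff proposed that they reflect a dimension inequality for singular rings in general. Below, (ID-1) is~\cite[Conjecture 1.3]{sw}, and (ID-2) appears in~\cite{sw:int,sw:sym} for $M=R$.

\begin{conj}\label{conj:id}
Let $(R,\m)$ be a local ring and $M$ a module with $R/\ann(M)$ quasi-unmixed. Let $\p,\q\in\supp(M)$ satisfy $\sqrt{\p+\q}=\m$. Then $\dim(R/\p)+\dim(R/\q)\leq\dim(M)$ in each of the following cases:
\begin{description}
\item[\rm(ID-1)] $\p$ is analytically unramified and $e(M_\p)=e(M)$;
\item[\rm(ID-2)] $\p$ and $\q$ are analytically unramified and $e(M)<e(M_\p)+e(M_\q)$.
\end{description}
\end{conj}

The main theorem of~\cite{sw} is (ID-1) when $R/\ann(M)$ contains a field. That paper also treats mixed characteristic $p$ when $p$ is part of a system of parameters generating a reduction of the maximal ideal. For rings containing a field, (ID-2) and (SP-2) are proved in~\cite{sw:int}. In~\cite{sw:sym} the conjectures are reduced to unramified regular local rings of mixed characteristic.

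Serre's positivity conjecture was recently proved by OpenAI~\cite{oai:serre}, with further proofs by Ma~\cite{ma} and Lau~\cite{lau}. Through the theorem of Kurano and Roberts, this gives (SP-1) for ramified rings. That theorem does not cover the unramified mixed characteristic case, to which the other statements reduce. To our knowledge, (SP-1) in that case and the other three statements in mixed characteristic have remained open.

Our main result settles all four. It makes no assumption on the ring and allows any number of primes.

\bigskip
\noindent\textbf{Theorem~\ref{thm:main}.}
\textit{Let $(R,\m)$ be a local ring and $M$ an $R$-module. Let $\p_1,\ldots,\p_s\in\supp(M)$, $s\geq2$, satisfy $\sqrt{\p_i+\p_l}=\m$ for $i\neq l$ and $\dim(M_{\p_i})+\dim(R/\p_i)=\dim(M)$ for all $i$. If $e(M)<\sum_ie(M_{\p_i})$, then}
\[ \sum_{i=1}^s\dim(R/\p_i)\leq(s-1)\dim(M). \]

The condition on $\dim(M_{\p_i})$ is automatic when $R/\ann(M)$ is catenary and equidimensional. Examples 6.1 and 6.5 of~\cite{sw} show that it cannot be omitted. The theorem is sharp for every $s$ (Example~\ref{ex:segre}).

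One input is available only as a preprint, namely the proof of Lech's conjecture~\cite{oai:lech}. We use it only for primes that are analytically ramified, and Example~\ref{ex:lech} explains why something of its strength is then needed. Conjectures~\ref{conj:sp} and~\ref{conj:id} are proved from published results alone.

For two primes we can say more: the amount by which $e(M_\p)+e(M_\q)$ exceeds $e(M)$ is visible on the tangent cone. Let $C_\delta(M)$ be the locus where the geometric tangent cone of $M$ has multiplicity at least $\delta$; see Section~\ref{sec:cone}.

\bigskip
\noindent\textbf{Theorem~\ref{thm:cone}.}
\textit{Let $\p,\q$ be as in Theorem~\ref{thm:main} with $s=2$, and put $\delta=e(M_\p)+e(M_\q)-e(M)>0$. Then}
\[ \dim(R/\p)+\dim(R/\q)\leq\dim(C_\delta(M))\leq\dim(M). \]

We outline the proof of the main theorem for two primes. Assume that $R$ is complete of dimension $d=\dim(M)$, and let $f_1,\ldots,f_d$ generate a reduction of $\m$. If $R$ contains a field, the $f_j$ define a finite projection of degree $e(M)$. When $\dim(R/\p)+\dim(R/\q)>d$, a point of $V(\p)$ and a different point of $V(\q)$ lie in the same fiber, and counting that fiber gives $e(M)\geq e(M_\p)+e(M_\q)$. This is the idea of~\cite{sw,sw:int}.

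In mixed characteristic such a projection need not exist~\cite[Example 6.8]{sw}. We look instead for two points at which the \emph{tilts} of the $f_j$ agree, while the tilt of $p$ is free to take two different values. The monomial theorem, applied to a tensor product of tilts over the residue field, shows that such points exist (Lemma~\ref{lem:exist}). Both are then points of one power series ring over a ring of Witt vectors, where our key lemma (Lemma~\ref{lem:key}) counts them.

Treating $p$ as a variable in this way is the point of view of Fargues and Fontaine~\cite{ff}, and products of tilts over the residue field are familiar from Scholze's theory of diamonds~\cite{berkeley}. The closest earlier method is that of Ma~\cite{ma}, who carries out Serre's reduction to the diagonal by means of the Witt vectors of a tilt. We do not use positivity.

Section~\ref{sec:defs} collects background. Sections~\ref{sec:main} and~\ref{sec:cone} prove the two theorems above. Section~\ref{sec:kr} deduces Conjecture~\ref{conj:sp}, and Section~\ref{sec:ex} contains examples.

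\section{Definitions and Background Results}\label{sec:defs}

\begin{defn}
Let $M$ be a module over a local ring $(R,\m)$. We write $e(\aaa,M)$ for the Hilbert--Samuel multiplicity of an $\m$-primary ideal $\aaa$, and $e(M)=e(\m,M)$. For $j\geq0$ put
\[ \mu_j(M)=\lim_{n\to\infty}j!\,\len(M/\m^nM)/n^j. \]
This is $0$, $e(M)$ or $\infty$ according as $\dim(M)$ is less than, equal to or greater than $j$. For a prime $\p$, put $e_\p(M)=e(M_\p)$ if $\p\in\supp(M)$ and
\begin{equation}\label{eq:star}
\dim(M_\p)+\dim(R/\p)=\dim(M),
\end{equation}
and put $e_\p(M)=0$ otherwise. We use the same notation over polynomial rings over a field. The prime $\p$ is \emph{analytically unramified} if the completion of $R/\p$ is reduced.
\end{defn}

A flat local homomorphism that extends the maximal ideal to the maximal ideal preserves lengths, hence also dimensions and multiplicities. We use this without comment.

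\begin{thm}[Nagata {\cite[(40.1)]{nagata}}]\label{thm:nagata}
If $\p$ is an analytically unramified prime of a local ring $R$ and $\Ht(\p)+\dim(R/\p)=\dim(R)$, then $e(R_\p)\leq e(R)$.
\end{thm}

Suppose that $R$ is complete. The Associativity Formula gives
\[ e_\p(M)=\sum_{\rr}\len(M_\rr)\,e(R_\p/\rr R_\p), \]
summed over the primes $\rr\subseteq\p$ with $\dim(R/\rr)=\dim(M)$. If $\p\subseteq\s$, Theorem~\ref{thm:nagata} applies to each of the excellent domains $R_\s/\rr R_\s$. Hence
\begin{equation}\label{eq:mono}
e_\p(M)\leq e_\s(M)\qquad\text{for $R$ complete and $\p\subseteq\s$.}
\end{equation}

\begin{thm}[Lech's conjecture; OpenAI \cite{oai:lech}]\label{thm:lech}
If $R\to R'$ is a flat local homomorphism of local rings, then $e(R)\leq e(R')$.
\end{thm}

Between regular rings, the comparison that we need is elementary.

\begin{lem}\label{lem:pull}
Let $P\to P'$ be a local homomorphism of regular local rings. Let $L\neq0$ be a $P$-module, $c=\dim(P)-\dim(L)$, and $L'=L\otimes_PP'$.
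\begin{enumerate}
\item[\rm(a)] If $P\to P'$ is flat with regular closed fiber, then $\dim(L')=\dim(P')-c$ and $e(L')=e(L)$.
\item[\rm(b)] In general, if $c\leq\dim(P')$, then $\mu_{\dim(P')-c}(L')\geq e(L)$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Lift a regular system of parameters of the closed fiber to $z_1,\ldots,z_h\in P'$. The map $P[Z_1,\ldots,Z_h]_{(\m_P,Z)}\to P'$, $Z_i\mapsto z_i$, takes a regular system of parameters to a regular system of parameters, so it is flat~\cite[23.1]{matsumura}. Adjoining the $Z_i$ raises $\dim(L)$ by $h$ and leaves $e(L)$ unchanged.

(b) We may complete $P'$. By~\cite[Theorem 1.1]{afh}, the map factors as $P\to P''\to P'$, where the first map is flat local with regular closed fiber and the second is surjective. Both $P''$ and $P'$ are regular, so the kernel of the surjection is generated by $\dim(P'')-\dim(P')$ elements. For a $P''$-module $H$ and $g$ in the maximal ideal $\n$ of $P''$, the module $g(H/\n^nH)$ is a quotient of $H/\n^{n-1}H$. Thus
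\[ \len(H/(gH+\n^nH))\geq\len(H/\n^nH)-\len(H/\n^{n-1}H). \]
These lengths are eventually polynomial in $n$, so $\mu_{j-1}(H/gH)\geq\mu_j(H)$ for $j\geq1$. Start from $\mu_{\dim(P'')-c}(L\otimes_PP'')=e(L)$, which holds by (a), and apply this inequality once for each generator of the kernel.
\end{proof}

\begin{lem}\label{lem:reduce}
Let $M$ be a module over a local ring $(R,\m,k)$. There is a flat local map $R\to\bar R$, with $\bar R$ complete and $\bar R/\m\bar R=\bar k$ an algebraic closure of $k$, having the following property. Put $\bar M=M\otimes_R\bar R$. Over each $\p\in\supp(M)$ lies a prime $\bar\p$ such that
\[ \dim(\bar R/\bar\p)=\dim(R/\p),\qquad\dim(\bar M_{\bar\p})=\dim(M_\p),\qquad e(\bar M_{\bar\p})\geq e(M_\p). \]
Theorem~\ref{thm:lech} is used only for the last inequality, and only when $\p$ is analytically ramified.
\end{lem}

\begin{proof}
Choose $\hat\p$ minimal over $\p\hat R$ with $\dim(\hat R/\hat\p)=\dim(R/\p)$. The map $R_\p\to\hat R_{\hat\p}$ is flat with zero-dimensional closed fiber, so it preserves dimensions of modules. If $\p$ is analytically unramified, that fiber is a field and $e(\hat M_{\hat\p})=e(M_\p)$. Otherwise, take a prime filtration of $M_\p$ and apply Theorem~\ref{thm:lech} to $R_\p/\rr R_\p\to\hat R_{\hat\p}/\rr\hat R_{\hat\p}$ for each factor of top dimension. Additivity gives $e(\hat M_{\hat\p})\geq e(M_\p)$.

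Now write $\hat R$ as a quotient of $Q=V[\![X_1,\ldots,X_N]\!]$, where $V$ is $k$ or a Cohen ring of $k$. Accordingly let $\bar V$ be $\bar k$ or $W(\bar k)$, and lift $k\to\bar k$ to $V\to\bar V$~\cite[29.2]{matsumura}. The ring $\bar Q=\bar V[\![X_1,\ldots,X_N]\!]$ is flat over $Q$; put $\bar R=\hat R\otimes_Q\bar Q$. Choose $\bar\p$ minimal over $\hat\p\bar R$ with $\dim(\bar R/\bar\p)=\dim(\hat R/\hat\p)$. Dimensions are preserved as before, and Lemma~\ref{lem:pull}(b) for $Q_{\hat\p}\to\bar Q_{\bar\p}$ gives $e(\bar M_{\bar\p})\geq e(\hat M_{\hat\p})$.
\end{proof}

Hochster~\cite{hochster} proved the next result for rings containing a field and showed that it follows from the direct summand conjecture, which Andr\'e~\cite{andre} proved in general.

\begin{thm}[Monomial theorem]\label{thm:monomial}
If $z_1,\ldots,z_a$ is a system of parameters of a local ring, then $(z_1\cdots z_a)^n\notin(z_1^{n+1},\ldots,z_a^{n+1})$ for all $n\geq0$.
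\end{thm}

Finally, we recall the basic facts on tilting. Let $k$ be a perfect field of characteristic $p$, and let $D$ be a domain that is a quotient of $W(k)[\![X_1,\ldots,X_N]\!]$. Let $D^+$ be its integral closure in an algebraic closure of its fraction field. The \emph{tilt} is the perfect $k$-algebra $T=\varprojlim_{y\mapsto y^p}D^+/pD^+$. A compatible system of $p$-power roots of $y\in D^+$ defines an element $y^\flat\in T$. Brackets denote Teichm\"uller lifts.

\begin{thm}[{\cite[\S3.2]{bms}}]\label{thm:tilt}
Fontaine's map identifies the $W(k)$-algebra $W(T)/(p-[p^\flat])$ with the $p$-adic completion of $D^+$, and sends $[y^\flat]$ to $y$. In particular $T/p^\flat T\cong D^+/pD^+$, with $(y^\flat)^{1/q}\mapsto y^{1/q}$ for each power $q$ of $p$.
\end{thm}

If $p=0$ in $D$, then $T=D^+$ and $p^\flat=0$, and the statement is immediate.

\section{The Main Theorem}\label{sec:main}

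Let $k$ be an algebraically closed field and $Q=V[\![X_1,\ldots,X_N]\!]$. We treat two cases together.
\begin{itemize}
\item In the \emph{equal case}, $V=k$ and $\Lambda=\{1,\ldots,N\}$.
\item In the \emph{mixed case}, $k$ has characteristic $p$, $V=W(k)$, $X_0=p$ and $\Lambda=\{0,\ldots,N\}$.
\end{itemize}
In both cases $(X_j)_{j\in\Lambda}$ is a regular system of parameters of $Q$.

Let $(O,\m_O,k')$ be a complete rank one valuation ring that contains $k$ and has algebraically closed fraction field. In the equal case put $A=O$, $V'=k'$ and $[t]=t$. In the mixed case put $A=W(O)$ and $V'=W(k')$. Consider the local homomorphisms
\[ Q\longrightarrow B=A[\![X_1,\ldots,X_N]\!]\longrightarrow Q'=V'[\![X_1,\ldots,X_N]\!]. \]
The composite is flat, and $\m_QQ'$ is the maximal ideal of $Q'$.

Let $\n$ be the maximal ideal of $B$, and let $\ttt$ be the union of the chain of ideals $[t]B$, $t\in\m_O$. Then $\n=\m_QB+\ttt$. The map $B\to Q'$ is surjective, and expanding in Teichm\"uller digits shows that
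\begin{equation}\label{eq:kernel}
\ttt\subseteq\ker(B\to Q')\subseteq\ttt+\n^n\qquad\text{for all }n.
\end{equation}

A \emph{point} is a tuple $\x=(x_j)_{j\in\Lambda}$ of elements of $\m_O$. To it we attach
\[ \bb_\x=(X_j-[x_j]:j\in\Lambda)B,\qquad O_\x=B/\bb_\x. \]

\begin{lem}\label{lem:points}
Let $\x$ be a point.
\begin{enumerate}
\item[\rm(a)] $O_\x$ is a rank one valuation domain. Its nonzero elements are the unit multiples of the images of the $[t]$ with $0\neq t\in O$.
\item[\rm(b)] $\bb_\x+\ttt=\n$. Moreover $\bb_\x\cap Q=\m_Q$ if and only if $\x=0$.
\item[\rm(c)] If $\bb_\x\subseteq\bb_{\mathbf y}$ for a point $\mathbf y$, then $\bb_\x=\bb_{\mathbf y}$.
\item[\rm(d)] The completion of $B_{\bb_\x}$ is a Noetherian regular local ring of dimension $\dim(Q)$.
\end{enumerate}
\end{lem}

\begin{proof}
For $0\neq\varpi\in\m_O$, the ring $A$ is complete with respect to $(\varpi)$ in the equal case and $(p,[\varpi])$ in the mixed case. Hence $X_j\mapsto X_j+[x_j]$, $1\leq j\leq N$, is an automorphism of $B$. It follows that $\bb_\x$ is generated by a regular sequence of length $\dim(Q)$, and that $O_\x$ is $O$ in the equal case and $W(O)/(p-[x_0])$ in the mixed case.

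(a) This is standard (see~\cite[Chapter 2]{ff}), but we give the argument. Only the mixed case with $x_0\neq0$ needs proof. As $p,\,p-[x_0]$ is a regular sequence in the $p$-adically complete ring $W(O)$, the ring $O_\x$ is $p$-torsion-free and $p$-adically separated. So a nonzero element has the form $p^nv$ with $v=[t]+pw$ and $t\notin x_0O$. Write $x_0=tt'$ with $t'\in\m_O$. Then
\[ p^nv=[x_0^nt](1+[t']w), \]
and the last factor is a unit. Conversely, each $[t]$ with $t\neq0$ divides a power of $p$, so it is a nonzerodivisor. Since $O$ is a rank one valuation ring, so is $O_\x$.

(b) The image of $X_j$ in $O_\x$ is $[x_j]$, which vanishes only if $x_j=0$.

(c) The prime $\bb_{\mathbf y}/\bb_\x$ of $O_\x$ is not maximal, so it is zero.

(d) The associated graded ring of $B_{\bb_\x}$ is a polynomial ring in $\dim(Q)$ variables over a field~\cite[16.2]{matsumura}.
\end{proof}

The key lemma says that multiplicities add when distinct points collide.

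\begin{lem}\label{lem:key}
Let $\x_1,\ldots,\x_s$ be points whose ideals $\bb_i=\bb_{\x_i}$ are distinct. Let $I$ be the image of $\bb=\bigcap_i\bb_i$ in $Q'$. Then $I$ is primary to the maximal ideal, and for every $Q$-module $M\neq0$,
\[ e(I,M\otimes_QQ')\geq\sum_{i=1}^se_{\bb_i\cap Q}(M). \]
If $s=2$, then $\len(Q'/I)\leq2$.
\end{lem}

\begin{proof}
Put $O_i=B/\bb_i$. We first show that
\begin{equation}\label{eq:count}
\len_B(H/\ttt H)\geq\sum_i\len_{B_{\bb_i}}(H_{\bb_i})
\end{equation}
for each finitely generated $B$-module $H$ for which the right side is finite. We use induction on the right side.

Suppose that $H_{\bb_i}\neq0$. Then $H/\bb_iH$ is a finitely generated $O_i$-module of positive rank. Modulo torsion it is free, because $O_i$ is a valuation domain. So there is an exact sequence
\[ 0\to H_1\to H\to O_i\to0. \]
Here $H_1$ is finitely generated, because $O_i$ is finitely presented over $B$. Each $[t]$ with $t\neq0$ is a nonzerodivisor on $O_i$, and $\ttt H=\bigcup_t[t]H$, so $H_1\cap\ttt H=\ttt H_1$. As $O_i/\ttt O_i=B/\n$, we get $\len(H/\ttt H)=\len(H_1/\ttt H_1)+1$. By Lemma~\ref{lem:points}(c), the right side of (\ref{eq:count}) also drops by exactly one in passing from $H$ to $H_1$. This proves (\ref{eq:count}).

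Since $\bb_i+\ttt=\n$, we have $\n^s\subseteq\bb+\ttt\subseteq\n$. Thus $I$ is primary to the maximal ideal, and (\ref{eq:kernel}) gives $B/(\bb^n+\ttt)=Q'/I^n$. Let $(P_i,\n_i)$ be the completion of $B_{\bb_i}$, and put $M'=M\otimes_QQ'$. Since $\bb B_{\bb_i}=\bb_iB_{\bb_i}$, the inequality (\ref{eq:count}) for $H=M\otimes_QB/\bb^n$ reads
\[ \len(M'/I^nM')\geq\sum_i\len(M\otimes_QP_i/\n_i^n). \]
With $d=\dim(M)$, it follows that $e(I,M')\geq\sum_i\mu_d(M\otimes_QP_i)$.

Put $\s_i=\bb_i\cap Q$. If $e_{\s_i}(M)\neq0$, then
\[ \dim(Q_{\s_i})-\dim(M_{\s_i})=\dim(Q)-d=\dim(P_i)-d. \]
Lemma~\ref{lem:pull}(b) for $Q_{\s_i}\to P_i$ now gives $\mu_d(M\otimes_QP_i)\geq e_{\s_i}(M)$, as required.

Finally, let $s=2$. The module $\bb_1/\bb\cong\bb_1O_2$ is a nonzero finitely generated ideal of $O_2$, so it is isomorphic to $O_2$. Hence $B/\bb$ is an extension of $O_1$ by $O_2$, and $B/(\bb+\ttt)$ has length at most $2$.
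\end{proof}

The next lemma produces the points. It takes the place of the dimension count on a product that is available over a field.

\begin{lem}\label{lem:exist}
Let $\p_1,\ldots,\p_s$ be primes of $Q$, and let $0\leq r\leq N$ satisfy $(s-1)r<\sum_i\dim(Q/\p_i)$. Then for a suitable $O$ there are points $\x_i=(x_{ij})_{j\in\Lambda}$, not all zero, such that $\p_i\subseteq\bb_{\x_i}$ for all $i$ and
\[ x_{1j}=x_{2j}=\cdots=x_{sj}\qquad\text{for }1\leq j\leq r. \]
\end{lem}

\begin{proof}
Step 1. Fix $i$, and put $D=Q/\p_i$ and $a_i=\dim(D)$. In the mixed case let $T_i$ be the tilt of $D$. In the equal case put $T_i=D$ and $y^\flat=y$. Let $\xi_{ij}=X_j^\flat\in T_i$ for $j\in\Lambda$. Choose a system of parameters $y_1,\ldots,y_{a_i}$ of $D$ and put $u_{ih}=y_h^\flat$. In the mixed case with $p\neq0$ in $D$, we take $y_1=p$ and $u_{i1}=\xi_{i0}$. We claim that
\begin{equation}\label{eq:rad}
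\sqrt{(u_{i1},\ldots,u_{ia_i})T_i}=\sqrt{(\xi_{ij}:j\in\Lambda)T_i}
\end{equation}
and that
\begin{equation}\label{eq:mon}
(u_{i1}\cdots u_{ia_i})^n\notin(u_{i1}^{n+1},\ldots,u_{ia_i}^{n+1})T_i\qquad\text{for all }n\geq0.
\end{equation}
In the equal case (\ref{eq:rad}) is clear and (\ref{eq:mon}) is Theorem~\ref{thm:monomial}.

In the mixed case, both ideals in (\ref{eq:rad}) contain $p^\flat$, and their images in $T_i/p^\flat T_i=D^+/pD^+$ have the same radical. Suppose that (\ref{eq:mon}) fails for some $n$, and let $q\geq n+1$ be a power of $p$. Take $q$th roots in the perfect ring $T_i$ and reduce modulo $p^\flat$. With $z_h=y_h^{1/q}$, we obtain
\[ (z_1\cdots z_{a_i})^n\in(z_1^{n+1},\ldots,z_{a_i}^{n+1},p)D^+. \]
The generator $p$ is redundant, since it equals $0$ or $z_1^q$. The resulting relation holds in a module-finite extension domain of $D$. That domain is local, as $D$ is complete, and the $z_h$ form a system of parameters for it. This contradicts Theorem~\ref{thm:monomial}.

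Step 2. Let $T=T_1\otimes_k\cdots\otimes_kT_s$ and $a=\sum_ia_i$. List all the $u_{ih}$ as $u_1,\ldots,u_a$, and let $\uu$ be the ideal they generate. A tensor product of nonzero vectors over $k$ is nonzero, so (\ref{eq:mon}) gives
\[ (u_1\cdots u_a)^n\notin(u_1^{n+1},\ldots,u_a^{n+1})T. \]
Let $\hat T$ be the $\uu$-adic completion of $T$. As $\uu$ is finitely generated, $\hat T$ is $\uu$-adically complete and $\hat T/\uu^n\hat T=T/\uu^n$~\cite[Tag 05GG]{stacks}. So the last display persists in $\hat T$. It says that the class of $1$ is nonzero in the \v Cech cohomology module
\[ H^a_\uu(\hat T)=\varinjlim_n\hat T/(u_1^n,\ldots,u_a^n)\hat T. \]

Let $\cc\subseteq\hat T$ be generated by the elements $\xi_{ij}-\xi_{1j}$ with $2\leq i\leq s$ and $1\leq j\leq r$. It has $(s-1)r<a$ generators, so $H^a_\cc(\hat T)=0$. Over any ring, the \v Cech cohomology of a finitely generated ideal depends only on its radical. Hence $\sqrt\cc\neq\sqrt{\uu\hat T}$. But $\cc\subseteq\sqrt{\uu\hat T}$ by (\ref{eq:rad}). Therefore some prime $\PP$ of $\hat T$ contains $\cc$ and does not contain $\uu$.

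Step 3. Since $\uu\hat T$ lies in the Jacobson radical, it extends to a nonzero proper ideal of the domain $\hat T/\PP$. Localize this domain at a maximal ideal, and dominate it by a valuation ring $O_0$ of an algebraic closure of its fraction field. Then $\uu O_0=\varpi O_0$ for a nonzero nonunit $\varpi$. Factor out the prime $\bigcap_n\varpi^nO_0$, localize at the prime $\sqrt{\varpi O_0}$, and complete. The result is a complete rank one valuation ring $O$ with algebraically closed fraction field. It receives a map $T\to O$ that kills the generators of $\cc$ and for which $\uu O$ is nonzero and proper.

Let $x_{ij}$ be the image of $\xi_{ij}$ in $O$. By (\ref{eq:rad}) these elements lie in $\m_O$ and are not all zero. By construction $x_{ij}=x_{1j}$ for $1\leq j\leq r$.

Step 4. It remains to check that $\p_i\subseteq\bb_{\x_i}$. The map $T_i\to O$ gives a $V$-algebra map $Q/\p_i\to O_{\x_i}$ with $X_j\mapsto[x_{ij}]$. This is clear in the equal case. In the mixed case it is the composite
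\[ Q/\p_i\to W(T_i)/(p-[\xi_{i0}])\to W(O)/(p-[x_{i0}])=O_{\x_i} \]
supplied by Theorem~\ref{thm:tilt}. The induced map $Q\to O_{\x_i}$ agrees on polynomials with $Q\to B\to O_{\x_i}$. Choose $t\in\m_O$ dividing every $x_{ij}$. Both maps send $(X_1,\ldots,X_N)^n$ into $[t]^nO_{\x_i}$, and $\bigcap_n[t]^nO_{\x_i}=0$ by Lemma~\ref{lem:points}(a). So the two maps coincide, and the second one kills $\p_i$.
\end{proof}

Together the two lemmas give a statement about Noetherian rings alone.

\begin{prop}\label{prop:secant}
Let $(R,\m)$ be a complete local ring with algebraically closed residue field, and $M\neq0$ an $R$-module. Let $\p_1,\ldots,\p_s$, $s\geq2$, be primes with $\sqrt{\p_i+\p_l}=\m$ for $i\neq l$. Let $f_1,\ldots,f_r\in\m$, where $(s-1)r<\sum_i\dim(R/\p_i)$. If $s\geq3$, assume that $(f_1,\ldots,f_r)$ is $\m$-primary.

Then there are a flat local map $R\to(R',\m')$ with $\m R'=\m'$ and an $\m'$-primary ideal $I$ containing $f_1,\ldots,f_r$ such that
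\[ e(I,M\otimes_RR')\geq\sum_ie_{\p_i}(M). \]
If $s=2$, we may take $\len(R'/I)\leq2$.
\end{prop}

\begin{proof}
Write $R$ as a quotient of a ring $Q$ as above, with $X_j\mapsto f_j$ for $1\leq j\leq r$. Regard the $\p_i$ as primes of $Q$, and take the points $\x_i$ of Lemma~\ref{lem:exist}.

We check that their ideals $\bb_i$ are distinct. If $\bb_i=\bb_l$ with $i\neq l$, then $\bb_i\supseteq\p_i+\p_l$, so $\x_i=\x_l=0$ by Lemma~\ref{lem:points}(b). For $s=2$ this is already impossible. For $s\geq3$ it forces $x_{hj}=0$ for all $h$ and $1\leq j\leq r$. Then each $\bb_h$ contains the $\m_Q$-primary ideal $\p_h+(X_1,\ldots,X_r)$. So all the points are zero, which is again impossible.

Put $R'=R\otimes_QQ'$, and let $I$ be the image in $R'$ of the ideal of Lemma~\ref{lem:key}. For $1\leq j\leq r$, the element $X_j-[x_{1j}]$ lies in every $\bb_i$ and maps to $f_j$, so $f_j\in I$. Since $\p_i\subseteq\bb_i\cap Q$, Lemma~\ref{lem:key} and (\ref{eq:mono}) give the remaining assertions.
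\end{proof}

\begin{thm}\label{thm:main}
Let $(R,\m)$ be a local ring and $M$ an $R$-module. Let $\p_1,\ldots,\p_s\in\supp(M)$, $s\geq2$, satisfy $\sqrt{\p_i+\p_l}=\m$ for $i\neq l$ and $\dim(M_{\p_i})+\dim(R/\p_i)=\dim(M)$ for all $i$. If $e(M)<\sum_ie(M_{\p_i})$, then
\[ \sum_{i=1}^s\dim(R/\p_i)\leq(s-1)\dim(M). \]
\end{thm}

\begin{proof}
Step 1. Replace $R,M,\p_i$ by the $\bar R,\bar M,\bar\p_i$ of Lemma~\ref{lem:reduce}. This preserves the hypotheses and both sides of the conclusion. After factoring out the annihilator of the module, we may assume that $R$ is complete of dimension $d=\dim(M)$, with algebraically closed residue field.

Step 2. Choose $f_1,\ldots,f_d$ generating a reduction $\aaa$ of $\m$~\cite[14.14]{matsumura}. If $\sum_i\dim(R/\p_i)>(s-1)d$, then Proposition~\ref{prop:secant} applies with $r=d$. As $\aaa R'\subseteq I$, it gives
\[ e(M)=e(\aaa R',M\otimes_RR')\geq e(I,M\otimes_RR')\geq\sum_ie(M_{\p_i}), \]
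contrary to hypothesis.
\end{proof}

\begin{cor}\label{cor:id}
Conjecture~\ref{conj:id} holds, even with ``quasi-unmixed'' weakened to ``catenary and equidimensional''. This does not depend on Theorem~\ref{thm:lech}.
\end{cor}

\begin{proof}
Every prime in $\supp(M)$ satisfies (\ref{eq:star}). For (ID-2), Step 1 above involves only analytically unramified primes. For (ID-1), we have $e(\bar M_{\bar\p})\geq e(M)$ because $\p$ is analytically unramified, and $e(\bar M_{\bar\q})\geq1$ trivially. So in both cases the hypotheses of Theorem~\ref{thm:main} hold over $\bar R$, and Step 2 applies.
\end{proof}

This also answers the question raised after~\cite[Example 6.5]{sw}: there is no counterexample among catenary, equidimensional rings that fail to be universally catenary.

\section{A Theorem on Tangent Cones}\label{sec:cone}

Let $M$ be a module over $(R,\m,k)$. Then $E=\gr_\m(M)\otimes_k\bar k$ is a graded module of dimension $\dim(M)$ over the polynomial ring $S=\Sym_k(\m/\m^2)\otimes_k\bar k$. For $\delta\geq1$ define
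\[ C_\delta(M)=\{\PP\in\spec(S):e_\PP(E)\geq\delta\}\subseteq\supp(E). \]
This set is stable under scaling. It is closed, by the Associativity Formula and the upper semicontinuity of multiplicity on varieties~\cite{bennett}.

An ideal of colength two determines a line in the tangent space. Its multiplicity is bounded in terms of the tangent cone along that line.

\begin{lem}\label{lem:line}
Let $(R,\m,k)$ be a local ring with $k$ algebraically closed, and let $\dim(M)=d\geq1$. Let $I$ be an ideal with $\len(R/I)=2$, and let $J$ be the prime of $S$ generated by the hyperplane $I/\m^2\subset S_1$. Then
\[ e(I,M)\leq e(M)+e_J(E). \]
\end{lem}

\begin{proof}
Put $I^*=J+S_+^2$. The initial submodule of $I^nM$ contains $(I^*)^nE$. As $E$ is generated in degree zero, the degree $i$ part of $(I^*)^nE$ is $(J^{2n-i}E)_i$ for $n\leq i<2n$, and is $E_i$ for $i\geq2n$. Hence
\begin{equation}\label{eq:line}
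\len(M/I^nM)\leq\len(M/\m^nM)+\sum_{j=1}^n\dim_k(E/J^jE)_{2n-j}.
\end{equation}

Choose a linear form $\lambda\notin J$, so that $S/J=k[\lambda]$. The spaces
\[ F_{h,b}=(J^hE/J^{h+1}E)_{h+b} \]
form a finitely generated bigraded module $F$ over $\gr_J(S)\cong S$. The kernel and cokernel of $\lambda$ on $F$ are finitely generated over $S/\lambda S$, whose action does not change $b$. So there is a $b_0$ such that $\lambda\colon F_{h,b}\to F_{h,b+1}$ is bijective for all $h$ and all $b\geq b_0$. For such $b$, the dimension of $F_{h,b}$ is the $k[\lambda]$-rank of $J^hE/J^{h+1}E$. Summing over $h<j$ gives
\[ \dim_k(E/J^jE)_i=\len(E_J/J^jE_J)\qquad\text{for }i\geq j+b_0. \]

This applies to the terms of (\ref{eq:line}) with $j\leq n-b_0$, and the other terms total $O(n^{d-1})$. Since $\dim(S/J)=1$, we have
\[ \len(E_J/J^jE_J)=e_J(E)\,j^{d-1}/(d-1)!+o(j^{d-1}). \]
So the sum in (\ref{eq:line}) equals $e_J(E)\,n^d/d!+o(n^d)$, and the lemma follows.
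\end{proof}

\begin{thm}\label{thm:cone}
Let $\p,\q$ be as in Theorem~\ref{thm:main} with $s=2$, and put $\delta=e(M_\p)+e(M_\q)-e(M)>0$. Then
\[ \dim(R/\p)+\dim(R/\q)\leq\dim(C_\delta(M))\leq\dim(M). \]
\end{thm}

As before, Theorem~\ref{thm:lech} is not needed if $\p$ and $\q$ are analytically unramified.

\begin{proof}
The second inequality is clear. The passage to $\bar R$ in Lemma~\ref{lem:reduce} leaves $S$ and $E$ unchanged and can only increase $\delta$. So we may assume that $R$ is complete and $k=\bar k$. By (\ref{eq:mono}) we have $\delta\leq e(M)$, so $C_\delta(M)$ contains the vertex $S_+$.

Let $r=\dim(C_\delta(M))$, and suppose that $r<\dim(R/\p)+\dim(R/\q)$. In particular $\dim(M)\geq1$. Choose $f_1,\ldots,f_r\in\m$ whose classes in $S_1$ have no common zero on $C_\delta(M)$ other than the vertex. Proposition~\ref{prop:secant} gives a ring $(R',\m',k')$ and a proper ideal $I$ of colength at most $2$ that contains the $f_j$ and satisfies
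\[ e(I,M\otimes_RR')\geq e(M)+\delta. \]
Since $\delta>0$, we have $I\neq\m'$, so the colength is exactly $2$. The field $k'$ constructed there is algebraically closed, being the residue field of $O$. Lemma~\ref{lem:line} therefore gives $e_J(E\otimes_kk')\geq\delta$, where $J\subset S'=S\otimes_kk'$ is generated by $I/\m'^2$.

Let $\PP=J\cap S$. This prime contains the classes of the $f_j$, and it is not the vertex. Because $k$ is algebraically closed, the flat map $S_\PP\to S'_J$ has regular closed fiber. By Lemma~\ref{lem:pull}(a), $e_\PP(E)=e_J(E\otimes_kk')\geq\delta$. Thus $\PP\in C_\delta(M)$, contradicting the choice of the $f_j$.
\end{proof}

\section{The Conjecture of Kurano and Roberts}\label{sec:kr}

For hypersurfaces, Theorem~\ref{thm:cone} yields Conjecture~\ref{conj:sp} together with a statement for primes whose dimensions are not complementary. Theorem~\ref{thm:lech} is not used here.

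\begin{thm}\label{thm:sp}
Let $(R,\m,k)$ be a regular local ring with primes $\p,\q$ such that $\sqrt{\p+\q}=\m$, and let $m,n\geq1$.
\begin{enumerate}
\item[\rm(a)] Suppose that $f\in\p^{(m)}\cap\q^{(n)}$ has $\m$-adic order $m+n-\delta$ with $\delta>0$. Then the initial form of $f$ vanishes to order at least $\delta$ along a closed cone in $\bar k^{\dim(R)}$ of dimension at least $\dim(R/\p)+\dim(R/\q)$.
\item[\rm(b)] If $\dim(R/\p)+\dim(R/\q)=\dim(R)$, then $\p^{(m)}\cap\q^{(n)}\subseteq\m^{m+n}$.
\end{enumerate}
\end{thm}

\begin{proof}
Apply Lemma~\ref{lem:reduce} to the module $R$, using only its assertions about dimension. The ring $\bar R$ is regular, and the order and initial form of $f$ do not change. Since $\bar\p$ and $\bar\q$ lie over $\p$ and $\q$, we have $f\in\bar\p^{(m)}\cap\bar\q^{(n)}$. So we may assume that $R$ is complete, and then every prime is analytically unramified.

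For $M=R/(f)$, every prime in the support satisfies (\ref{eq:star}), and
\[ e(M)=m+n-\delta,\qquad e(M_\p)\geq m,\qquad e(M_\q)\geq n. \]
The set $C_\delta(M)$ is the locus where the initial form of $f$ has order at least $\delta$. Thus (a) follows from Theorem~\ref{thm:cone}. A nonzero form cannot vanish on all of $\bar k^{\dim(R)}$, so (a) implies (b).
\end{proof}

\section{Examples}\label{sec:ex}

The first example shows that neither inequality in Theorem~\ref{thm:main} can be improved, for any $s$.

\begin{ex}\label{ex:segre}
Let $k$ be an infinite field. Let $R=M$ be the quotient of $k[\![Y_1,\ldots,Y_n,Z_1,\ldots,Z_n]\!]$ by the elements $Y_iZ_j-Y_jZ_i$. This is the completed cone over $\mathbb P^1\times\mathbb P^{n-1}$. It has dimension $n+1$ and multiplicity $n$, and it is regular away from the closed point. For $c\in k$, the prime
\[ \p_c=(Z_1-cY_1,\ldots,Z_n-cY_n) \]
has $\dim(R/\p_c)=n$ and $e(R_{\p_c})=1$. Any two of these primes have sum $\m$.

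With $s=n+1$ of them, the theorem applies, and its conclusion is the equality $sn=(s-1)(n+1)$. With $s=n\geq2$ of them, the multiplicities add up to exactly $e(R)$, and the conclusion fails because $n^2>(n-1)(n+1)$.
\end{ex}

The second example shows that the first inequality of Theorem~\ref{thm:cone} is attained, and that $\delta$ cannot be replaced by $\delta+1$.

\begin{ex}
Let $a,b,c\geq1$ and $\delta\geq4$. Put
\[ R=\mathbb C[\![X_1,\ldots,X_a,Y_1,\ldots,Y_b,Z_1,\ldots,Z_c]\!],\qquad f=X_1Y_1(Z_1^\delta+\cdots+Z_c^\delta). \]
Take $M=R/(f)$, $\p=(Y,Z)$ and $\q=(X,Z)$. Then $e(M)=\delta+2$ and $e(M_\p)=e(M_\q)=\delta+1$. Away from $Z=0$, the form $f$ has order at most $3$. So $C_\delta(M)=V(Z)$ has dimension $a+b=\dim(R/\p)+\dim(R/\q)$, while $C_{\delta+1}(M)=V(Z,X_1Y_1)$ has dimension $a+b-1$.
\end{ex}

The last example accounts for the use of Theorem~\ref{thm:lech}.

\begin{ex}\label{ex:lech}
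Let $(P,\n,k)$ be any local ring of dimension $d$, and let $\PP\neq\n$ be a prime with $\Ht(\PP)+\dim(P/\PP)=d$. Put $P'=k[\![Z_1,\ldots,Z_d]\!]$, let $R$ be the fiber product $P\times_kP'$, and let $M=P\oplus P'$. Let $\p$ be the preimage of $\PP$ in $R$, and let $\q$ be the kernel of $R\to P'$.

Both primes satisfy (\ref{eq:star}), their sum is the maximal ideal, and $\dim(R/\p)+\dim(R/\q)>d$. Moreover
\[ e(M)=e(P)+1,\qquad e(M_\p)=e(P_\PP),\qquad e(M_\q)=1. \]
Theorem~\ref{thm:main} therefore gives $e(P_\PP)\leq e(P)$. So, in its full generality, the main theorem contains Theorem~\ref{thm:nagata} with the analytically unramified hypothesis removed. That statement was a question of Nagata~\cite[A2]{nagata}, and its equivalence with Lech's conjecture goes back to Larfeldt and Lech~\cite{ll}.
\end{ex}

\begin{thebibliography}{99}

\bibitem{andre} Y. Andr\'e, \emph{La conjecture du facteur direct}, Publ. Math. IH\'ES \textbf{127} (2018), 71--93.

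\bibitem{afh} L. L. Avramov, H.-B. Foxby and B. Herzog, \emph{Structure of local homomorphisms}, J. Algebra \textbf{164} (1994), 124--145.

\bibitem{bennett} B. M. Bennett, \emph{On the characteristic functions of a local ring}, Ann. of Math. \textbf{91} (1970), 25--87.

\bibitem{bms} B. Bhatt, M. Morrow and P. Scholze, \emph{Integral $p$-adic Hodge theory}, Publ. Math. IH\'ES \textbf{128} (2018), 219--397.

\bibitem{ff} L. Fargues and J.-M. Fontaine, \emph{Courbes et fibr\'es vectoriels en th\'eorie de Hodge $p$-adique}, Ast\'erisque \textbf{406} (2018).

\bibitem{hochster} M. Hochster, \emph{Contracted ideals from integral extensions of regular rings}, Nagoya Math. J. \textbf{51} (1973), 25--43.

\bibitem{kr} K. Kurano and P. Roberts, \emph{The positivity of intersection multiplicities and symbolic powers of prime ideals}, Compositio Math. \textbf{122} (2000), 165--182.

\bibitem{ll} T. Larfeldt and C. Lech, \emph{Analytic ramifications and flat couples of local rings}, Acta Math. \textbf{146} (1981), 201--208.

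\bibitem{lau} E. Lau, \emph{A classical proof of positivity of Serre's intersection numbers}, arXiv:2611.35847.

\bibitem{ma} L. Ma, \emph{A short proof of Serre positivity}, arXiv:2611.31796.

\bibitem{matsumura} H. Matsumura, \emph{Commutative ring theory}, Cambridge University Press, 1986.

\bibitem{nagata} M. Nagata, \emph{Local rings}, Interscience, 1962.

\bibitem{oai:lech} OpenAI, \emph{Lech's multiplicity conjecture}, preprint, September 23, 2026, \texttt{github.com/openai/math}.

\bibitem{oai:serre} OpenAI, \emph{Positivity of Serre's intersection multiplicity}, preprint, September 23, 2026, \texttt{github.com/openai/math}.

\bibitem{sw} S. Sather-Wagstaff, \emph{Multiplicities and a dimension inequality for unmixed modules}, arXiv:math/0212107.

\bibitem{sw:int} S. Sather-Wagstaff, \emph{Intersections of symbolic powers of prime ideals}, arXiv:math/0104175.

\bibitem{sw:sym} S. Sather-Wagstaff, \emph{On symbolic powers of prime ideals}, arXiv:math/0207068.

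\bibitem{berkeley} P. Scholze and J. Weinstein, \emph{Berkeley lectures on $p$-adic geometry}, Princeton University Press, 2020.

\bibitem{serre} J.-P. Serre, \emph{Alg\`ebre locale. Multiplicit\'es}, Lecture Notes in Math. \textbf{11}, Springer, 1965.

\bibitem{stacks} The Stacks Project Authors, \emph{The Stacks project}, \texttt{stacks.math.columbia.edu}.

\end{thebibliography}

\end{document}
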